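\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\numberwithin{equation}{section}

\title{Semiconjugacy and smoothness for actions of $\SL(n,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a $C^\infty$ action of a finite-index subgroup of $\SL(n,\Z)$, $n\geq3$, on $\T^n$ that has standard homotopy data and lifts to $\R^n$. Such an action is semiconjugate to an affine one. In 2010, Katok and Rodriguez Hertz proved, for real-analytic actions, that the semiconjugacy is a diffeomorphism outside finitely many fibers. We prove this for $C^\infty$ actions.\par
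More generally, on any closed $n$-manifold, a measurable conjugacy with the linear action is smooth outside a finite set. Together with a theorem of Brown and Lee, this shows that every smooth action of a lattice in $\SL(n,\R)$ on a closed $n$-manifold with positive entropy is, up to finite index, algebraic on an open set.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns smooth actions of $\SL(n,\Z)$, $n\geq3$, and of its finite-index subgroups on closed manifolds of dimension $n$. The Zimmer program predicts that, in this dimension, the linear action on $\T^n$ is the only source of positive entropy. From now on, $\Gamma$ is a finite-index subgroup of $\SL(n,\Z)$, $n\geq3$, and $m$ is the Haar measure of $\T^n$.

Actions with an Anosov element are well understood. An action $\alpha$ of $\Gamma$ on $\T^n$ has \emph{standard homotopy data} if each $\alpha(\gamma)$ is homotopic to $\gamma$. Brown, Rodriguez Hertz and Wang \cite{BRHW17}, extending work of Margulis and Qian \cite{MQ01}, proved that if such an action lifts to $\R^n$, then on a finite-index subgroup it is semiconjugate to the linear action. If some $\alpha(\gamma)$ is Anosov, the semiconjugacy is a diffeomorphism.

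Without an Anosov element, the semiconjugacy can collapse sets. Katok and Lewis \cite{KL96} built real-analytic examples by blowing up finite orbits, and these suggested that nothing can go wrong away from a finite set. Katok and Rodriguez Hertz \cite{KRH10} confirmed this for real-analytic actions that preserve an ergodic measure whose support is not contained in a ball. Their proof linearizes the action near a periodic point by a theorem of Cairns and Ghys \cite{CG97}, which requires analyticity. To our knowledge, the $C^\infty$ case has been open since then. We settle it here.

\begin{maintheorem}\label{thm:A}
Let $\alpha$ be a $C^\infty$ action of $\Gamma$ on $\T^n$ with standard homotopy data, whose restriction to some finite-index subgroup lifts to $\R^n$. Then there are an affine action $\alpha_0$, a finite $\alpha_0$-invariant set $F$, and a semiconjugacy $\pi$ from $\alpha$ to $\alpha_0$, homotopic to the identity, such that
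\[
\pi:\T^n\setminus\pi^{-1}(F)\longrightarrow\T^n\setminus F
\]
is a $C^\infty$ diffeomorphism.
\end{maintheorem}

The lifting hypothesis holds if $\alpha$ preserves a probability measure, and also if $\Gamma=\SL(n,\Z)$ and $n\geq5$; see \cite{BRHW17}.

\subsection{Measurable conjugacies}

Let $\alpha$ be a $C^\infty$ action of a subgroup $\Gamma'\subset\Gamma$ on a closed $n$-manifold $M$, and let $\Delta$ be either $\{I\}$ or $\{\pm I\}$. A \emph{measurable conjugacy} for $\Gamma'$ is a measurable map $h:\T^n\to M$ such that, on a set of full measure,
\[
h(\gamma x)=\alpha(\gamma)h(x)\quad\forall\gamma\in\Gamma',
\qquad
h(x)=h(x')\iff x'\in\Delta x.
\]

\begin{maintheorem}\label{thm:B}
Let $\alpha$ be a $C^\infty$ action of $\Gamma$ on a closed $n$-manifold $M$, and let $h$ be a measurable conjugacy for $\Gamma$. Then there is a finite set $F\subset\T^n$, invariant under $\Gamma$ and $\Delta$, such that $h$, after modification on a null set, induces a $C^\infty$ diffeomorphism from $(\T^n\setminus F)/\Delta$ onto an open invariant subset of $M$.
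\end{maintheorem}

Brown and Lee \cite{BL24} obtain a measurable conjugacy from positive entropy alone. The next statement is the only one that depends on their preprint.

\begin{maincorollary}\label{cor:C}
Let a lattice in $\SL(n,\R)$, $n\geq3$, act by $C^\infty$ diffeomorphisms on a closed $n$-manifold, and suppose that some element has positive topological entropy. Then a finite-index subgroup preserves a nonempty open set on which it is $C^\infty$ conjugate to a linear action on $(\T^n\setminus F)/\Delta$, with $F$ finite.
\end{maincorollary}

\subsection{Outline of the proof}

\begin{enumerate}
\item \emph{Trapping.} By \cite{KRH16}, $h$ is smooth along almost every leaf of certain linear foliations, and it has approximate derivatives of all orders almost everywhere. We show that the image of a typical line cannot fold back across a typical stable hypersurface. Boxes bounded by these hypersurfaces therefore trap the images of linear boxes. Hence the support $Y\subset\T^n\times M$ of the graph of $h$ has a single point over almost every $x$. See Section \ref{sec:trap}.

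\item \emph{From almost every point to every point.} We run a random walk on $\Gamma$. By Step (1), the only stationary measure on $Y$ that projects to $m$ is the one carried by the graph, and its Lyapunov exponents are those of the linear action. Large finite orbits equidistribute, so only finitely many finite orbits have noticeably different exponents above them. Away from these, the derivative of $\alpha$ along a random path grows at nearly the linear rates, with high probability and from \emph{every} starting point in $Y$. See Section \ref{sec:growth}.

\item \emph{Smoothness.} The uniform estimates give $\|D^kh\|\leq C\|Dh\|^k$ almost everywhere, locally uniformly outside a finite set. For $k=2$ this says that $1/\|Dh\|$ is locally Lipschitz. Its zero set is invariant and null, and therefore finite. On the complement, all derivatives of $h$ are locally bounded. Theorem \ref{thm:A} follows from Theorem \ref{thm:B} and the trapping boxes. See Section \ref{sec:smooth}.
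\end{enumerate}

\begin{remark}
The proof of Theorem \ref{thm:B} uses neither superrigidity nor a linearization at a periodic point. It applies to every finitely generated Zariski dense subgroup of $\SL(n,\Z)$ that contains a Cartan subgroup, as defined in Section \ref{sec:cartan}.
\end{remark}

\subsection{Relation with the Zimmer program}

Smooth actions of $\Gamma$ on closed manifolds of dimension less than $n-1$ factor through finite groups \cite{BFH20}. In dimension $n$, Fisher and Melnick \cite{FM24} conjecture a classification in which the actions with positive entropy are assembled from linear tori punctured at finitely many points. Corollary \ref{cor:C} produces such a punctured torus. It does not describe the action at the punctures or on the rest of the manifold, and we do not prove the full conjecture.

The earlier results on smoothness that we know assume analyticity \cite{KRH10}, an Anosov element \cite{MQ01,BRHW17}, or a dominated splitting \cite{Lee24}. Without such hypotheses, the conjugacy was known to be smooth along leaves and, in the sense of Whitney, on compact sets of large measure \cite{KK07,KRH07,KRH16}. Those results use only an abelian subgroup, and they are our starting point.

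\subsection{Relation with semiconjugacies on surfaces}

Carrasco, F.~Rodriguez Hertz, J.~Rodriguez Hertz and Ures \cite{CRRU26} prove that Handel's semiconjugacy has cellular fibers. They first show that injectivity almost everywhere is incompatible with folds of invariant manifolds, using holonomy and the Sard argument of \cite{RRTU11}. They then trap fibers in polygons with invariant sides. In this way a statement about one measure controls all the fibers.

Step (1) is their argument, carried out for a conjugacy that is only measurable. As they point out, the boxes go back to \cite{KRH07,KRH16}, and the conclusion of Section \ref{sec:trap} is close to the topological results of those two papers. What is new here is the use made of the trapping in Steps (2) and (3), where it controls the derivative cocycle over every point outside a finite set.

Some devices in those steps are also borrowed. Recurrence away from finite orbits by means of a drift function is due to Eskin and Margulis \cite{EM04}; see also \cite{BQ11}. The passage from stationary measures to uniform estimates, and from these to the distribution of stable directions, is familiar from the theory of expansion on average \cite{DK07,Chu20,DD24}.

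\section{Preliminaries}

We embed $M$ in a Euclidean space and give it the induced metric. Thus $h$ may be regarded as a vector-valued function.

\subsection{Cartan subgroups}\label{sec:cartan}

A \emph{Cartan subgroup} is a subgroup $A\cong\Z^{n-1}$ of $\SL(n,\Z)$ whose nontrivial elements are hyperbolic and simultaneously diagonalizable, with positive eigenvalues. The units of a totally real number field of degree $n$ provide one inside $\Gamma$. Fix it, and let $e_1,\dots,e_n$ be an eigenbasis, with coordinates $z_1,\dots,z_n$. \emph{Coordinate} lines, hyperplanes and boxes are taken with respect to this basis. For each $i$ there is $a_i\in A$ that expands $e_i$ and contracts $H_i=\{z_i=0\}$.

\begin{theorem}[{\cite[Theorem 1]{KRH16}}]\label{thm:KRH16}
Let $\Z^{n-1}$ act by $C^\infty$ diffeomorphisms on a closed $n$-manifold, $n\geq3$, preserving a probability measure $\mu$ that is ergodic for every finite-index subgroup. Suppose that all nontrivial elements of the suspension have positive entropy. Then there is a metric isomorphism $\kappa$ to an affine Cartan action on $\T^n$ or $\T^n/\pm I$, with Haar measure, such that for every $r<\infty$:
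\begin{enumerate}
\item on almost every stable manifold of any element, $\kappa$ coincides almost everywhere with a $C^r$ diffeomorphism onto a linear stable leaf;
\item $\kappa$ is $C^r$ in the sense of Whitney on compact sets of measure arbitrarily close to $1$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:leaves}
Let $h$ be a measurable conjugacy for $A$.
\begin{enumerate}
\item For every $k$, almost all of $\T^n$ is covered by countably many measurable sets, on each of which $h$ coincides with a $C^k$ diffeomorphism between open sets. In particular, $\mu=h_*m$ is absolutely continuous.
\item On almost every hyperplane $H$ parallel to $H_i$, the map $h$ coincides almost everywhere with a $C^\infty$ diffeomorphism $h_H$ from $H$ onto a stable manifold of $\alpha(a_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The measure $\mu$ satisfies the hypotheses of Theorem \ref{thm:KRH16}, because the linear model does. After passing to a finite-index subgroup of $A$, the graph of $\kappa\circ h$ lifts to a finite-to-one joining of two Cartan actions on $\T^n$. Every ergodic joining of such actions is the Haar measure on a finite union of translates of a subtorus \cite{KK02,EL03}. Hence $\kappa\circ h$ agrees almost everywhere with a map that is locally an affine isomorphism followed by the quotient map. This gives (2).

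For (1), extend $\kappa$ from a compact Whitney set to a $C^k$ map. The critical values of the extension form a null set, and $\kappa_*\mu$ is Haar measure. So the extension is a local diffeomorphism at $\mu$-almost every point of the compact set, and we may invert it.
\end{proof}

By (1), $h$ has approximate derivatives $D^kh(x)$ of all orders at almost every $x$, and they obey the chain rule almost everywhere. We write $P(x)=Dh(x)$. It is an isomorphism from $\R^n$ onto $T_{h(x)}M$. If $h$ is equivariant under $\gamma$, then
\begin{equation}\label{eq:P}
D\alpha(\gamma)\,P(x)=P(\gamma x)\,\gamma.
\end{equation}
In particular, $\alpha(a_i)$ has the same Lyapunov exponents for $\mu$ as $a_i$.

By (2), on almost every coordinate line $\ell$ the map $h$ coincides almost everywhere with a smooth immersion $h_\ell$. By Fubini's theorem and the density theorem, the derivatives of $h_H$ and $h_\ell$ are almost everywhere the restrictions of the approximate derivatives of $h$.

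\subsection{Pesin blocks}

We use the following form of Pesin's absolute continuity theorem \cite{BP07}.

\begin{theorem}\label{thm:Pesin}
For a hyperbolic invariant measure of a $C^2$ diffeomorphism of a closed manifold, almost every point lies in a compact set, called a \emph{Pesin block}, on which the local stable manifolds have uniform size and vary continuously in the $C^1$ topology. Their holonomies between nearby smooth transversals are absolutely continuous, with Jacobians bounded away from $0$ and $\infty$.
\end{theorem}

\subsection{Random walks}

Let $\nu$ be a probability measure on $\Gamma$ whose support $S$ is finite, contains the identity, and generates $\Gamma$ as a semigroup. Let $\gamma_1,\gamma_2,\dots$ be independent with law $\nu$, and put
\[
g_j=\gamma_j\cdots\gamma_1,\qquad x_j=g_jx.
\]
A probability measure $\eta$ on a $\Gamma$-space is \emph{stationary} if $\nu*\eta=\eta$.

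\begin{theorem}[\cite{BFLM11,BQ11}]\label{thm:BQ}
Every ergodic stationary measure on $\T^n$ is either $m$ or the uniform measure on a finite orbit. Every sequence of distinct finite orbits equidistributes to $m$. Every proper closed invariant subset of $\T^n$ is finite.
\end{theorem}

The group $\Gamma$ is Zariski dense in $\SL(n,\R)$. We therefore have the following results of Furstenberg, Oseledets, Guivarc'h--Raugi and Goldsheid--Margulis; see \cite{BQ16}.

\begin{theorem}\label{thm:linear}
There are numbers $\lambda>0$ and $\lambda'<\lambda$ with the following properties. Put $\Lambda_1=\lambda$ and $\Lambda_2=\lambda+\lambda'$.
\begin{enumerate}
\item For $k=1,2$ and each nonzero $\zeta\in\bigwedge^k(\R^n)^*$, almost surely $\frac1j\log|\zeta\circ g_j^{-1}|\to\Lambda_k$. Also, $\frac1j\log\|g_j^{-1}\|\to\lambda$ almost surely.
\item Almost surely there is a unit vector $v$, unique up to sign, with $\frac1j\log|g_jv|\to-\lambda$. For a covector $\zeta$, the exponential growth rate of $|\zeta\circ g_j^{-1}|$ is $\lambda$ if $\zeta(v)\neq0$, and at most $\lambda'$ if $\zeta(v)=0$.
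\item For each nonzero homogeneous polynomial $q$, almost surely $q(v)\neq0$.
\item $\frac1j\E\log|g_jw|$ converges to a positive number, uniformly over unit vectors $w$.
\end{enumerate}
\end{theorem}

By (4), after replacing $\nu$ with a convolution power, we may assume that
\begin{equation}\label{eq:expand}
\int\log\frac{|\gamma w|}{|w|}\,d\nu(\gamma)\geq1\qquad\forall w\neq0.
\end{equation}
By (3) and compactness, for each $k$ there is $\theta_k>0$ such that every homogeneous polynomial $q$ of degree $k$, with values in a fixed Euclidean space, satisfies
\begin{equation}\label{eq:poly}
|q(v)|\geq\theta_k\|q\|\qquad\text{with probability at least }9/10.
\end{equation}
Finally, Poincar\'e recurrence gives the following fact.
\begin{itemize}
\item[(R)] If $\varphi$ is measurable and finite almost everywhere, then for almost every $x$, almost surely, $\varphi(x_j)$ is bounded along a subsequence.
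\end{itemize}

\section{\texorpdfstring{$h$}{h} is continuous almost everywhere}\label{sec:trap}

In this section $h$ is a measurable conjugacy for $A$.

\subsection{Plaques}

By Lemma \ref{lem:leaves} and Lusin's theorem, almost all of $\T^n$ is covered by countably many compact sets $E$ with these properties:
\begin{itemize}
\item $h$ coincides on $E$ with a $C^2$ diffeomorphism $\phi$;
\item $h(E)$ lies in a Pesin block of each $\alpha(a_i)$;
\item for $w\in E$ and $H=w+H_i$, the map $h_H$ is defined and agrees with $\phi$ to first order at $w$, and $h_H(w+\cdot)$ depends continuously on $w$ in the local $C^1$ topology.
\end{itemize}
Let $x\neq-x$ be a point of $E$ that is a density point of $E$, and also a density point of $E\cap(x+\R e_i)$ in its line for every $i$. Almost every point of $\T^n$ is of this kind for some $E$.

We center the coordinates $z$ at $x$, and use $\phi^{-1}$ to define coordinates $y$ near $h(x)$. In these coordinates, $h$ is the identity on $E$. For $r_0>0$ small, set
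\[
Q=[-r_0,r_0]^n,\qquad I_i=\{t:\ |t|<r_0/2,\ te_i\in E\}.
\]
If $t\in I_i$ and $H=\{z_i=t\}$, then on a ball of radius $2nr_0$ about $te_i$ the map $h_H$ is $C^1$-close to the inclusion. The image of this ball meets $Q$ in a graph
\[
W_i(t)=\{y\in Q:\ y_i=f_{i,t}(\hat y)\},\qquad f_{i,t}(0)=t.
\]
Here $\hat y$ denotes the coordinates other than $y_i$, and $f_{i,t}$ is $\frac14$-Lipschitz for the maximum norm. We call $W_i(t)$ a \emph{plaque}. For fixed $i$, the plaques are pieces of local stable manifolds of a Pesin block. They are pairwise disjoint, and hence ordered by $t$.

\subsection{Absence of folds}

\begin{lemma}\label{lem:folds}
For almost every $t\in I_i$ and almost every coordinate line $\ell$,
\[
z\in\ell\cap Q\ \text{ and }\ h_\ell(z)\in W_i(t)\quad\Longrightarrow\quad z_i=t.
\]
\end{lemma}

\begin{proof}
We first show that almost every $z\in Q$ satisfies
\begin{equation}\label{eq:typical}
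h(z)\in W_i(t)\ \text{ with }t\in I_i\quad\Longrightarrow\quad z_i=t.
\end{equation}
Let $X$ be a set of full measure on which $h$ identifies only the orbits of $\Delta$. For almost every $t\in I_i$, almost every point of $W_i(t)$ has the form $h(w)$, where $w\in X$ is close to $x$ and $w_i=t$. By Theorem \ref{thm:Pesin}, the remaining points of $\bigcup_tW_i(t)$ form a set of zero volume, and hence of zero $\mu$-measure. So for almost every $z\in X\cap Q$ with $h(z)\in W_i(t)$, we have $h(z)=h(w)$ for such a point $w$. Then $z\in\Delta w$. Both points are close to $x$, and $x\neq-x$, so $z=w$. This proves \eqref{eq:typical}.

Now define
\[
u(y)=\Leb\{t\in I_i:\ f_{i,t}(\hat y)<y_i\},\qquad y\in Q.
\]
The holonomy $t\mapsto f_{i,t}(\hat y)$ has Jacobian bounded below, so $u$ is Lipschitz in $y_i$. Since the plaques are uniformly Lipschitz graphs, $u$ is Lipschitz on $Q$. On $W_i(t)$ it takes the constant value
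\[
\tau(t)=\Leb\bigl(I_i\cap(-\infty,t)\bigr).
\]
The map $\tau$ sends Lebesgue measure on $I_i$ to Lebesgue measure on an interval.

Let $N$ be the set of points of $\ell\cap Q$ at which \eqref{eq:typical} fails or $h_\ell\neq h$. For almost every $\ell$, it has zero length. As $h_\ell$ is smooth and $u$ is Lipschitz, the set $u(h_\ell(N)\cap Q)$ is null. Thus almost every plaque $W_i(t)$ misses $h_\ell(N)$, and the stated implication holds for that plaque. Fubini's theorem concludes the proof.
\end{proof}

\subsection{Trapping boxes}

\begin{proposition}[Trapping]\label{prop:trap}
Let $x$ be as above. There are arbitrarily small open sets $B\ni h(x)$, and open coordinate boxes $R\ni x$, such that:
\begin{enumerate}
\item $\partial B$ lies in a union of $2n$ plaques $W_i(t)$ with $t\neq0$;
\item $h(z)\in B$ for almost every $z\in R$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $r$ small, the density of $I_i$ at $0$ allows us to choose $t_i^\pm\in I_i$, with $r\leq\pm t_i^\pm\leq2r$, for which Lemma \ref{lem:folds} holds. Put
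\[
R=\prod_i(t_i^-,t_i^+),\qquad
B=\{y\in Q:\ f_{i,t_i^-}(\hat y)<y_i<f_{i,t_i^+}(\hat y)\ \ \forall i\}.
\]
A point of $\overline B$ satisfies $|y_i|\leq2r+\frac14|y|_\infty$ for all $i$, so $|y|_\infty\leq3r$. Hence $B$ is a small open neighborhood of $h(x)$, and (1) holds.

By Lemma \ref{lem:folds}, for almost every coordinate line $\ell$ the connected set $h_\ell(\ell\cap R)$ misses $\partial B$. So $1_B\circ h$ is almost everywhere constant on almost every coordinate segment in $R$. It is therefore almost everywhere constant on $R$. It equals $1$ at the points of $E$ close to $x$, and these have positive measure.
\end{proof}

Let $Y\subset\T^n\times M$ be the support of the measure $(\mathrm{id},h)_*m$.

\begin{corollary}\label{cor:Y}
For almost every $x$, the only point of $Y$ above $x$ is $(x,h(x))$.
\end{corollary}

\begin{proof}
We have $Y\cap(R\times M)\subset R\times\overline B$, and $B$ is arbitrarily small.
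\end{proof}

\section{A criterion for uniform growth}\label{sec:growth}

For a nonempty finite invariant set $F\subset\T^n$, we write
\[
\rho(x)=\min\{1,\operatorname{dist}(x,F)\}.
\]

\subsection{Drift away from a finite set}

Let $Z$ be a compact metric $\Gamma$-space and $p:Z\to\T^n$ a continuous equivariant map. For a continuous function $c:S\times Z\to\R$, put
\[
\bar c(z)=\int c(\gamma,z)\,d\nu(\gamma),\qquad
c_j(z)=\sum_{l=1}^jc(\gamma_l,g_{l-1}z).
\]

\begin{lemma}\label{lem:drift}
Suppose that $\int\bar c\,d\eta<0$ for every stationary measure $\eta$ on $Z$ with $p_*\eta=m$. Then there is a finite invariant set $F_c\subset\T^n$, empty if $c$ is constant, with the following property. Given a nonempty finite invariant set $F\supset F_c$, a number $T>\max\{0,\max\bar c\}$, and $\beta>0$, there is $C$ such that for every $z$ with $x=p(z)\notin F$, with probability at least $1-\beta$,
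\[
c_j(z)-T\log\rho(x_j)\leq C-T\log\rho(x)\qquad\forall j\geq0.
\]
\end{lemma}

\begin{proof}
Let $F_c$ be the union of the finite orbits $O$ such that $p^{-1}(O)$ carries a stationary measure with $\int\bar c\,d\eta\geq0$. Suppose there were infinitely many such orbits. A weak limit of the corresponding measures would be stationary, would satisfy $\int\bar c\,d\eta\geq0$, and would project to $m$ by Theorem \ref{thm:BQ}. This contradicts the hypothesis, so $F_c$ is finite.

For $x\notin F$, let $b(\gamma,x)=\log\rho(x)-\log\rho(\gamma x)$, and let $\bar b(x)$ be its $\nu$-average. The function $b$ is bounded for $\gamma\in S$. By \eqref{eq:expand}, $\bar b\leq-1$ in a punctured neighborhood of $F$. Setting $\bar b=-1$ on $F$ therefore makes $\bar b$ upper semicontinuous on $\T^n$. We claim that
\begin{equation}\label{eq:negative}
\int(\bar c+T\,\bar b\circ p)\,d\eta<0\qquad\text{for every stationary }\eta.
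\end{equation}
It is enough to consider ergodic $\eta$. If $\eta$ is carried by $p^{-1}(F)$, the integrand is at most $\max\bar c-T<0$. Otherwise, $\eta(p^{-1}(F))=0$. In that case $b$ is a bounded measurable coboundary for the stationary process, so $\int\bar b\circ p\,d\eta=0$. Moreover, $p_*\eta$ is either $m$ or the uniform measure on a finite orbit outside $F_c$, so $\int\bar c\,d\eta<0$. This proves \eqref{eq:negative}.

Put $d_j(z)=c_j(z)+T\log\rho(x)-T\log\rho(x_j)$. There is $J\geq1$ such that $\E\,d_J(z)\leq-1$ for all $z\notin p^{-1}(F)$. If not, for every $J$ there is a point $z^J$ for which the measure $\eta_J=\frac1J\sum_{j<J}\nu^{*j}*\delta_{z^J}$ satisfies
\[
\int(\bar c+T\,\bar b\circ p)\,d\eta_J=\frac1J\,\E\,d_J(z^J)>-\frac1J.
\]
By upper semicontinuity, a weak limit of the $\eta_J$ would contradict \eqref{eq:negative}.

The variables $d_J(z)$ are uniformly bounded. So for some small $s>0$ we have $\E\,e^{sd_J(z)}\leq1-s/2$ for all $z\notin p^{-1}(F)$. By the Markov property, $\sum_j\E\,e^{sd_j(z)}$ is bounded by a constant $C'$ independent of $z$. Hence $\sup_jd_j(z)>C$ has probability at most $C'e^{-sC}$.
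\end{proof}

\subsection{Growth of the derivative cocycle}

From now on, $h$ is a measurable conjugacy for $\Gamma$. The compact set $Y$ is then invariant under the diagonal action. Fix
\[
\eps=\tfrac1{10}\min\{\lambda,\lambda-\lambda'\}.
\]
For $\omega\in\bigwedge^kT_y^*M$, write $\omega_j=\omega\circ D\alpha(g_j)^{-1}$. This is a form at the point $\alpha(g_j)y$.

\begin{proposition}\label{prop:growth}
There are a nonempty finite invariant set $F$ and $K>0$ with the following property. For all $\beta,\delta>0$ there is $C$ such that, if $(x,y)\in Y$, $x\notin F$, $k\in\{1,2\}$, and $\omega\in\bigwedge^kT_y^*M$ has norm $1$, then with probability at least $1-\beta$, for all $j\geq0$,
\begin{align}
\bigl|\log|\omega_j|-j\Lambda_k\bigr|&\leq\eps j+C-K\log\rho(x),\label{eq:growth}\\
\rho(x_j)&\geq C^{-1}e^{-\delta j}\rho(x).\label{eq:recurrence}
\end{align}
\end{proposition}

\begin{proof}
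Let $Z$ be the projectivization of the bundle $\bigwedge^kT^*M$ pulled back to $Y$. Let $c$ be the function whose sums are $c_j=\log(|\omega_j|/|\omega|)$. Consider a stationary measure $\eta$ on $Z$ that projects to $m$. By Corollary \ref{cor:Y}, $\eta$-almost every point lies above $(x,h(x))$, with $x$ typical for $m$. At such a point, \eqref{eq:P} gives
\begin{equation}\label{eq:covector}
\omega_j=\bigl(\omega\circ P(x)\bigr)\circ g_j^{-1}\circ P(x_j)^{-1}.
\end{equation}
By Birkhoff's theorem, $c_j/j$ converges almost surely. By (R), $P(x_j)$ and its inverse are bounded along a subsequence, so the limit is $\Lambda_k$ by Theorem \ref{thm:linear}(1). Thus $\int\bar c\,d\eta=\Lambda_k$.

Lemma \ref{lem:drift} now applies to the four functions $\pm(c-\Lambda_k)-\eps$, $k=1,2$. Let $F$ be the union of their exceptional sets and $\{0\}$. Since $\rho\leq1$, the lemma gives \eqref{eq:growth}. Applying it to the constant function $-\delta$, with this $F$ and $T=1$, gives \eqref{eq:recurrence}.
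\end{proof}

\section{\texorpdfstring{$h$}{h} is a diffeomorphism}\label{sec:smooth}

We keep the set $F$ of Proposition \ref{prop:growth}. The notation $a\lesssim b$ means that $a\leq C\rho(x)^{-K}b$, where $C$ and $K$ do not depend on $x$, on the time $j$, or on the random path. These constants may change from line to line. We always take $x$ in an invariant set of full measure on which $(x,h(x))\in Y$ and all the almost everywhere statements established so far hold.

\subsection{Distortion of the first derivative}

\begin{proposition}\label{prop:distortion}
For almost every $x$, $\ \|P(x)\|\,\|P(x)^{-1}\|\lesssim1$.
\end{proposition}

\begin{proof}
Choose orthogonal unit covectors $\xi,\xi'$ at $h(x)$ such that $\zeta=\xi\circ P(x)$ and $\zeta'=\xi'\circ P(x)$ have the least and the greatest possible norm. We must show that $|\zeta|/|\zeta'|\gtrsim1$.

With positive probability, \eqref{eq:growth} holds for $\xi$, $\xi'$ and $\xi\wedge\xi'$, and also $|\zeta'(v)|\geq\theta_1|\zeta'|$, by \eqref{eq:poly}. Fix a typical path in this event. The sine of the angle between $\xi_j$ and $\xi_j'$ is
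\[
s_j=\frac{|\xi_j\wedge\xi_j'|}{|\xi_j|\,|\xi_j'|}\lesssim e^{-(\lambda-\lambda'-3\eps)j}\leq e^{-7\eps j}.
\]
Since also $s_j\leq1$, we get $\sum_js_j\leq C-K\log\rho(x)$.

Put $\sigma_j=|\xi_j|/|\xi_j'|$. The logarithm of the expansion of a covector in one step is a Lipschitz function of its direction, uniformly over $S$. Therefore $|\log\sigma_{j+1}-\log\sigma_j|\leq Cs_j$. As $\sigma_0=1$, the sequence $\sigma_j$ converges to a limit $\sigma\gtrsim1$.

We compute this limit from \eqref{eq:covector}. Write $\zeta=t\zeta'+\zeta''$, where $t=\zeta(v)/\zeta'(v)$ and $\zeta''(v)=0$. By Theorem \ref{thm:linear}(2), $|\zeta''\circ g_j^{-1}|/|\zeta'\circ g_j^{-1}|\to0$. Along a subsequence on which $P(x_j)$ and its inverse are bounded, it follows that $\sigma_j\to|t|$. Hence
\[
1\lesssim\sigma=\frac{|\zeta(v)|}{|\zeta'(v)|}\leq\frac{|\zeta|}{\theta_1|\zeta'|}.\qedhere
\]
\end{proof}

\subsection{Higher derivatives}

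\begin{proposition}\label{prop:higher}
For every $k\geq1$ and almost every $x$, $\ \|D^kh(x)\|\lesssim\|P(x)\|^k$, with constants depending on $k$.
\end{proposition}

\begin{proof}
The case $k=1$ is trivial. Let $k\geq2$, and assume the result for smaller orders.

Extend each $\alpha(\gamma)^{-1}$, $\gamma\in S$, to a map $\Phi_\gamma$ on a tubular neighborhood of $M$, by composing it with the nearest-point retraction. Then $h=\Phi_\gamma\circ h\circ\gamma$ almost everywhere. With $v$ as in Theorem \ref{thm:linear}, put
\[
v_j=g_jv,\qquad w_j^{l}=D^lh(x_j)(v_j,\dots,v_j).
\]
The chain rule gives
\[
w_{j-1}^k=D\Phi_{\gamma_j}(h(x_j))\,w_j^k+r_j,\qquad
|r_j|\leq C\sum|w_j^{l_1}|\cdots|w_j^{l_p}|,
\]
where the sum is over positive integers with $l_1+\dots+l_p=k$ and $p\geq2$. Let
\[
L_j=D\Phi_{\gamma_1}(h(x_1))\cdots D\Phi_{\gamma_j}(h(x_j)),
\]
with $L_0$ the identity. For $j\geq1$, $L_j$ is the orthogonal projection onto $T_{h(x_j)}M$ followed by $D\alpha(g_j)^{-1}$. Iterating,
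\begin{equation}\label{eq:series}
w_0^k=\sum_{j=1}^JL_{j-1}r_j+L_Jw_J^k\qquad\forall J\geq1.
\end{equation}

Let $\delta>0$, to be chosen below in terms of $k$ only. If $C$ is large enough, the following hold simultaneously with positive probability:
\begin{itemize}
\item \eqref{eq:growth} for each member of an orthonormal basis of $T^*_{h(x)}M$, and \eqref{eq:recurrence};
\item $\|g_j^{-1}\|\leq Ce^{(\lambda+\eps)j}$ and $|v_j|\leq Ce^{-(\lambda-\eps)j}$ for all $j$;
\item $|w_0^k|\geq C^{-1}\|D^kh(x)\|$.
\end{itemize}
The last item comes from \eqref{eq:poly}, applied to the polynomial $D^kh(x)(w,\dots,w)$. Fix a typical path in this event. The first item gives $\|L_j\|\lesssim e^{(\lambda+\eps)j}$.

Let $\xi$ be a member of the basis. By \eqref{eq:covector}, $|\xi_j|\leq\|P(x)\|\,\|g_j^{-1}\|\,\|P(x_j)^{-1}\|$. Combining this with Proposition \ref{prop:distortion} at the point $x_j$, we obtain
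\[
\|P(x_j)\|\leq C\rho(x_j)^{-K_1}\,\frac{\|g_j^{-1}\|}{|\xi_j|}\,\|P(x)\|
\lesssim\rho(x_j)^{-K_1}e^{2\eps j}\,\|P(x)\|,
\]
where $K_1$ is the exponent in that proposition. The induction hypothesis at $x_j$ then gives
\[
|r_j|\leq C\rho(x_j)^{-K_2}\bigl(\|P(x_j)\|\,|v_j|\bigr)^k
\lesssim\rho(x_j)^{-K_3}e^{-k(\lambda-3\eps)j}\,\|P(x)\|^k.
\]
The exponents $K_2$ and $K_3=K_2+kK_1$ do not depend on $\delta$. We take $\delta=\eps/K_3$. By \eqref{eq:recurrence}, and because $k\geq2$ and $\lambda\geq10\eps$,
\[
|L_{j-1}r_j|\lesssim e^{(\lambda+2\eps-k(\lambda-3\eps))j}\,\|P(x)\|^k\leq e^{-2\eps j}\,\|P(x)\|^k.
\]

By (R), $\|D^kh(x_J)\|$ is bounded along a subsequence. Along it, $L_Jw_J^k\to0$, since $\lambda+\eps<k(\lambda-\eps)$. So \eqref{eq:series} yields $|w_0^k|\lesssim\|P(x)\|^k$, and the third item finishes the induction.
\end{proof}

\subsection{Smoothness outside a finite set}

\begin{proof}[Proof of Theorem \ref{thm:B}]
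Let $\psi=1/\|P\|$, where we use the norm $\|P\|^2=\sum_i|Pe_i|^2$.

Since $n\geq3$, any two basis vectors $e_i,e_{i'}$ lie in a common coordinate hyperplane. By Lemma \ref{lem:leaves}(2), on almost every line parallel to $e_i$, each function $Pe_{i'}$ therefore agrees almost everywhere with a smooth function whose derivative is $D^2h(e_i,e_{i'})$. For $i'=i$ this smooth function never vanishes, because $h_\ell$ is an immersion. Hence, on such a line, $\psi$ agrees almost everywhere with a smooth function, and Proposition \ref{prop:higher} gives
\[
|\partial_i\psi|\leq C\,\frac{\|D^2h\|}{\|P\|^2}\lesssim1.
\]
Almost every pair of points in a coordinate box is joined by $n$ coordinate segments along which these statements hold. Thus $\psi$ agrees almost everywhere with a locally Lipschitz function on $\T^n\setminus F$, which we still denote by $\psi$.

By \eqref{eq:P}, the ratio $\psi(\gamma x)/\psi(x)$ is essentially bounded above and below for each $\gamma$. So $F\cup\{\psi=0\}$ is a closed invariant set. It is null because $P$ is finite almost everywhere. By Theorem \ref{thm:BQ}, it is finite. Let $F'$ be its orbit under $\Delta$.

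On $\T^n\setminus F'$, the function $\|P\|$ is locally bounded. By Proposition \ref{prop:higher}, so is $\|D^kh\|$ for every $k$. As $h$ is smooth on almost every coordinate line, integration by parts shows that the distributional derivative $\partial_i^kh$ is $D^kh(e_i,\dots,e_i)$, and is therefore locally bounded. Elliptic regularity for the operators $\sum_i\partial_i^{2k}$ implies that $h$ agrees almost everywhere with a $C^\infty$ map on $\T^n\setminus F'$. We replace $h$ by this map.

Since $\psi$ is continuous, $\|P\|$ is locally bounded below. By Proposition \ref{prop:distortion}, $\|P^{-1}\|$ is then locally bounded, so $h$ is a local diffeomorphism. By continuity, it is $\Gamma$-equivariant and $\Delta$-invariant everywhere on $\T^n\setminus F'$. In particular, $\Delta$ acts freely there.

Suppose that $h(x)=h(x')$ with $x'\notin\Delta x$. Then small neighborhoods of $x$ and $x'$ are mapped diffeomorphically onto the same open set. This contradicts the injectivity of $h$ modulo $\Delta$ on a set of full measure. Hence $h$ induces a diffeomorphism from $(\T^n\setminus F')/\Delta$ onto an open invariant set.
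\end{proof}

\subsection{The fibers of the semiconjugacy}

We need two more results from the literature.

\begin{theorem}[\cite{BRHW17}]\label{thm:BRHW}
Under the hypotheses of Theorem \ref{thm:A}, there are a finite-index subgroup $\Gamma_1\subset\Gamma$ and a continuous map $\pi:\T^n\to\T^n$, homotopic to the identity, such that $\pi\circ\alpha(\gamma)=\gamma\circ\pi$ for all $\gamma\in\Gamma_1$.
\end{theorem}

\begin{theorem}[\cite{KRH07}]\label{thm:KRH07}
Let $\pi$ be a semiconjugacy, homotopic to the identity, from a $C^2$ action of a Cartan subgroup on $\T^n$, $n\geq3$, to its linear action. There is a unique invariant measure that projects to $m$, and $\pi$ is a metric isomorphism for this measure. Every fiber of $\pi$ is connected.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $\Gamma_1$ and $\pi$ from Theorem \ref{thm:BRHW}. We may assume that $\Gamma_1$ is normal in $\Gamma$ and that $A\subset\Gamma_1$. By Theorem \ref{thm:KRH07}, $\pi$ has a measurable inverse $h$, which is a measurable conjugacy for $A$ with $\Delta=\{I\}$.

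By continuity, $\pi\circ h_H$ is the identity on almost every coordinate hyperplane $H$. Let $x$ be typical, and let $B$ be a box from Proposition \ref{prop:trap}, chosen with its plaques on such hyperplanes. Then $x\notin\pi(\partial B)$. The fiber $\pi^{-1}(x)$ is connected and contains $h(x)$, so it lies in $B$. As $B$ is arbitrarily small, $\pi^{-1}(x)=\{h(x)\}$ for almost every $x$. It follows that $h$ is equivariant under all of $\Gamma_1$.

By Theorem \ref{thm:B}, there is a finite set $F$ such that $h$ is a $C^\infty$ diffeomorphism from $\T^n\setminus F$ onto an open set $U$. By continuity, $\pi\circ h$ is the identity on $\T^n\setminus F$. So for \emph{every} $x\notin F$, the fiber $\pi^{-1}(x)$ meets $U$ only at $h(x)$. This point is isolated in a connected fiber, and hence is the whole fiber. Therefore $U=\pi^{-1}(\T^n\setminus F)$, and $\pi|_U$ is the inverse of $h$.

It remains to pass from $\Gamma_1$ to $\Gamma$. For $\gamma\in\Gamma$, the map $\gamma^{-1}\circ\pi\circ\alpha(\gamma)$ is also a semiconjugacy for $\Gamma_1$ homotopic to the identity. Its difference with $\pi$ lifts to a bounded map into $\R^n$ that intertwines $\alpha(a_1)$ with an affine map whose linear part $a_1$ is hyperbolic. Such a map is constant. Thus $\pi\circ\alpha(\gamma)=\alpha_0(\gamma)\circ\pi$ for an affine map $\alpha_0(\gamma)$, and $\alpha_0$ is an action because $\pi$ is onto. Finally, replace $F$ by its $\alpha_0$-orbit, which is finite.
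\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Brown and Lee \cite{BL24} prove that, under these hypotheses, a finite-index subgroup preserves a probability measure for which its action is metrically isomorphic to an affine action of positive entropy on $\T^n$ or $\T^n/\pm I$, with Haar measure. On a smaller finite-index subgroup, this affine action lifts to $\T^n$. By Margulis superrigidity, its linear part identifies a further finite-index subgroup with a finite-index subgroup $\Gamma$ of $\SL(n,\Z)$. Since $H^1(\Gamma,\R^n)=0$, the affine action has a finite orbit; see \cite{Mar91} for both facts. On the stabilizer of a point of this orbit the action is conjugate by a translation to the linear one, and Theorem \ref{thm:B} applies.
\end{proof}

\end{document}
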